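\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\ii}{\mathrm i}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\x}{\mathbf x}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[The lower edge of very sparse sample covariance matrices]{Local law and Gaussian limit at the lower edge of very sparse sample covariance matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be the biadjacency matrix of a bipartite Erd\H{o}s--R\'enyi graph with about $n$ vertices on each side. We take the average degree $d$ below the invertibility threshold $\log n$, so that $A$ has a large kernel. We prove that the smallest positive singular value of $A$ is $\sqrt d\,|\nu|/(2n)$, up to a relative error that vanishes as $d$ grows, where $\nu$ is the difference between the numbers of rows and columns of the Karp--Sipser core. For square matrices and every sufficiently large fixed $d$, this singular value is of exact order $n^{-1/2}$. If $d\to\infty$ arbitrarily slowly and $d\le(1-\delta)\log n$, it is asymptotically distributed as $\sqrt{de^{-d}/(2n)}$ times the absolute value of a standard Gaussian.
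\end{abstract}

\maketitle

\section{Introduction}

The extreme eigenvalues of a sample covariance matrix decide whether a signal can be detected and how stably a linear system can be solved. For sparse data the basic model is $A^TA$, where $A$ has about $n$ rows and columns and independent Bernoulli entries of mean $p=d/n$. Hwang, Lee and Schnelli \cite{HLS} proved a local law and a Tracy--Widom limit at the upper edge for $p\gg n^{-2/3}$, and predicted Gaussian fluctuations for smaller $p$. For symmetric matrices, that transition is understood for $d\ge n^{\varepsilon}$ \cite{HLY,HK,HY}. The local law of \cite{HLS} excludes the origin when $A$ is square, and the origin is the subject of this paper.

For dense rectangular matrices the lower edge is located by the Bai--Yin law \cite{BY}. For square matrices the least singular value follows Edelman's law \cite{Ed}, which Tao and Vu \cite{TV} showed to be universal and Che and Lopatto \cite{CL} extended to $d\ge n^{\varepsilon}$. Basak and Rudelson \cite{BR} proved that invertibility has a sharp threshold at $d=\log n$. They also bounded the least singular value from below, within a factor $n^{o(1)}$ of the expected order, when $d\ge\log(1/p)$ and no row or column vanishes. Bipartite graphs with degree of order $\log n$ are studied further in \cite{DWWZ,AW}.

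Below the threshold $A$ is singular, and for bounded $d$ its kernel has dimension proportional to $n$. The kernel itself is well understood: Bordenave, Lelarge and Salez \cite{BLS} found the asymptotic rank of diluted graphs, and Glasgow, Kwan, Sah and Sawhney \cite{GKSS} described the rank exactly. Coste and Salez \cite{CS} showed that the limiting spectrum has extended states at zero when $d>e$, so the kernel is not isolated on the macroscopic scale. These results do not say how far the kernel lies from the rest of the spectrum. To our knowledge, not even a polynomial lower bound on this distance was known for large bounded $d$. The work on bounded degree in \cite{SSS,HH} concerns shifted matrices, and the sharp edge results of \cite{HMY} concern regular graphs.

We determine this distance. It is governed by a single integer, the \emph{index} $\nu$, which measures how far the Karp--Sipser core is from being square. Although $A$ is square, its core is not, and the core obeys the Bai--Yin law for its own random shape. An index that repels eigenvalues from the origin is familiar from chiral random matrix theory \cite{Ve}. Here the index is random and asymptotically Gaussian, so the Gaussian behaviour predicted in \cite{HLS} for the upper edge has a counterpart at the lower edge, with a different cause.

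The proof rests on a local law for the core, valid down to the scale $|\nu|/n$ even when the degree is bounded. Several ingredients adapt known ideas. The conditional uniformity of the core goes back to \cite{KS,AFP}, and local resampling to \cite{BHY}. We obtain concentration from recursive moment estimates, as in \cite{LS,HLS} (see also \cite{Ch}). The contraction of moments under a tree recursion is in the spirit of \cite{FHS,AB}, and the exclusion of outliers follows the principle of \cite{BS}.

Three questions remain open here. We do not identify the exact limit law at a fixed $d$, we do not reach all $d>e$, and our limit theorem omits the range $d=(1-o(1))\log n$.

Section \ref{sec:model} contains the model, the results and an outline. Section \ref{sec:core} describes the core. The local laws are proved in Section \ref{sec:local} and the main theorems in Section \ref{sec:edge}.

\begin{remark}[Notational remark 1]
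Limits refer to $n\to\infty$. Constants $c,C$ may change from line to line. They never depend on $n$, and depend on $d$ only when written $C_d$. We write $\sigma_+(X)$ for the smallest positive singular value of $X$, and $X^+$ for its Moore--Penrose inverse. Thus $\|X^+\|=1/\sigma_+(X)$.
\end{remark}

\section{The model and main results}\label{sec:model}

\subsection{Motivating examples}
The minimal norm least squares solution of $Av=b$ is $A^+b$. For a sparse design matrix, $1/\sigma_+(A)$ is therefore the worst-case amplification of noise in $b$. In graph language, $(-\sigma_+(A),\sigma_+(A))$ is the largest interval around zero that contains no nonzero adjacency eigenvalue of the bipartite graph.

\subsection{Definitions and notations}

\begin{definition}
Let $|M-n|,|N-n|\le n^{3/5}$ and $d\le\log n$, where $M,N,d$ may depend on $n$. The $M\times N$ matrix $A$ has independent Bernoulli entries of mean $p=d/n$. We denote by $\Gamma$ the bipartite graph on its rows and columns.
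\end{definition}

\begin{definition}[Core and index]
\emph{Leaf removal} repeatedly deletes a vertex of degree zero, or a vertex of degree one (a \emph{leaf}) together with its neighbour (its \emph{partner}). The graph that remains is the \emph{core}. It has minimum degree at least two and does not depend on the order of the deletions \cite{BG}. The \emph{index} $\nu$ is the number of core rows minus the number of core columns. We write $K$ for $d^{-1/2}$ times the submatrix of $A$ on the core.
\end{definition}

As in \cite{HLS}, we linearize:
\[
H=\begin{pmatrix}0&K\\K^T&0\end{pmatrix},\qquad G(z)=(H-z)^{-1},\qquad Q(\eta)=\operatorname{Im}G(\ii\eta)=\eta(H^2+\eta^2)^{-1}.
\]
The diagonal blocks of $G(\ii\eta)$ are those of $\ii Q(\eta)$. We set $g_j=Q_{jj}$ for columns $j$ and $h_k=Q_{kk}$ for rows $k$, and write $\av g=n^{-1}\sum_jg_j$, and similarly for other averages. The matrix $\eta Q(\eta)$ increases with $\eta$ and $Q(\eta)/\eta$ decreases, so doubling $\eta$ changes $g_j$ and $h_k$ by at most a factor two. We have the Ward identity $\sum_y|G_{xy}|^2=Q_{xx}/\eta$ and the index identity
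\begin{equation}\label{eq:index}
\av h-\av g=\frac{\nu}{n\eta}.
\end{equation}

\subsection{Main results}

\begin{theorem}\label{thm:main}
For all $\varepsilon,\delta>0$ there is $d_0$ such that, if $d_0\le d\le\log n$, then
\[
\Prob\Big(|\nu|\ge n^\delta\ \text{ and }\ \Big|\frac{2n\,\sigma_+(A)}{\sqrt d\,|\nu|}-1\Big|>\varepsilon\Big)\to0 .
\]
\end{theorem}

Together with the behaviour of the index, this gives the limit law and its crossover to the Bai--Yin value. Let $\mathcal Z$ be a standard Gaussian variable.

\begin{theorem}\label{thm:gauss}
Suppose that $d\to\infty$ and $d\le(1-\delta)\log n$ for some $\delta>0$.
\begin{enumerate}
\item If $(M-N)/\sqrt{2ne^{-d}}\to a\in\mathbb R$, then $\sqrt{2ne^{d}/d}\;\sigma_+(A)\to|a+\mathcal Z|$ in distribution.
\item If $|M-N|/\sqrt{ne^{-d}}\to\infty$, then $\sigma_+(A)/(\sqrt p\,|\sqrt M-\sqrt N|)\to1$ in probability.
\end{enumerate}
\end{theorem}

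\begin{theorem}\label{thm:fixed}
Let $M=N=n$. For every sufficiently large fixed $d$,
\[
\lim_{C\to\infty}\liminf_{n\to\infty}\Prob\big(C^{-1}\le\sqrt n\,\sigma_+(A)\le C\big)=1 .
\]
Moreover,
\[
\lim_{d\to\infty}\limsup_{n\to\infty}\,\sup_t\big|\Prob\big(\sqrt{2ne^d/d}\;\sigma_+(A)\le t\big)-\Prob(|\mathcal Z|\le t)\big|=0.
\]
\end{theorem}

\subsection{Outline of proofs}
Removing a column from the core, together with a small tree attached to it, gives the core of a smaller matrix. The removed tree is attached to uniformly random rows. This yields $1/g_j\approx\eta+d^{-1}\sum_ih_{k_i}$ with random $k_i$, and hence $\av g(\eta+\av h)\approx1$. With \eqref{eq:index}, this places the edge of the singular value density of $K$ at $|\nu|/(2n)$.

The main difficulty is to exclude a single outlier when the errors in these relations are of constant order. Individual entries $h_k$ do not concentrate. We show, however, that their dependence on $\eta$ is the same for nearly all $k$, up to a polynomially small error. The exceptional fraction of rows is much smaller than $1/|\nu|$, too small to carry an eigenvector. Analytic continuation then allows us to expand inside the gap. The expected number of outliers turns out to be at most a constant $\theta<1$ times itself, plus a small error, and so it tends to zero.

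\begin{remark}[Notational remark 2]
Fix $\varepsilon,\delta\in(0,1/10)$. We choose a small $\varepsilon'$, then a small $\gamma$, and finally a large $d_0$.
\begin{itemize}
\item $X\prec Y$, or $X=O_\prec(Y)$, means $|X|\le n^{C\gamma}Y$ for large $n$, with an absolute constant $C$.
\item $o_d(1)$ is a deterministic quantity that can be made arbitrarily small by taking $d_0$, and then $n$, large.
\item An event holds \emph{with overwhelming probability} (w.o.p.) if its probability is at least $1-n^{-D}$, where $D$ can be made arbitrarily large by increasing $d_0$. Our random variables are polynomially bounded, so such events may be inserted into or removed from expectations.
\item $\kappa\in[n^\delta,n^{2/3}]$ is a deterministic parameter, and $\eta_0=\kappa/n$.
\end{itemize}
All statements remain valid if $A$ loses a bounded number of rows or columns, and if rows and columns are exchanged.
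\end{remark}

\section{The Karp--Sipser core}\label{sec:core}

\subsection{Irregular vertices}
After leaf removal, keep deleting vertices with fewer than $d/4$ remaining neighbours. The surviving vertices are \emph{regular}, and all others are \emph{irregular}. Link two irregular vertices if their distance in $\Gamma$ is at most two, and call the resulting classes \emph{clusters}. A \emph{piece} is a connected component of the graph induced on the non-core vertices. Each piece lies in a cluster.

At most one cluster contains a given vertex $x$ or a neighbour of $x$. Call it $S(x)$, and put $s(x)=|S(x)|$, with $s(x)=0$ if there is none. Let $V(x)$ be the set of vertices within distance two of $S(x)\cup\{x\}$. The \emph{exceptional set} $\mathcal E$ consists of those $x$ for which $V(x)$ spans a cycle. We call $x$ \emph{typical} if $s(x)=0$ and $|\deg x-d|\le d^{2/3}$.

\begin{lemma}\label{lem:structure}
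The following hold. For (1)--(3) it suffices that $|M-n|,|N-n|\le n/10$.
\begin{enumerate}
\item $\Prob(s(x)\ge l)\le e^{-cdl}+n^{-D}$ for $l\ge1$, with an absolute $c>0$.
\item W.o.p., all degrees are at most $\log^2n$, all clusters have at most $C\log n/d$ vertices, and $|\mathcal E|\le n^{2\gamma}$. Also, every nonzero submatrix of $A$ whose columns lie in a cluster $S$ has $\sigma_+\ge ce^{-2|S|}$.
\item Let $\Gamma_1,\Gamma_2$ differ only in the edges at one vertex. Call that vertex and its neighbours in either graph \emph{touched}. A cluster (piece) of $\Gamma_1$ with no touched vertex consists of irregular (non-core) vertices of $\Gamma_2$.
\item W.o.p., $\sum_{x\text{ not typical}}\big(d\,e^{s(x)}|V(x)|\big)^{20}\le n/d$.
\end{enumerate}
\end{lemma}

\begin{proof}
By a union bound, w.o.p.\ all degrees are at most $\log^2n$ and
\begin{equation}\label{eq:sparse}
\text{every set of $l\le\log^{10}n$ vertices spans at most $1.1\,l+C_0$ edges,}
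\end{equation}
where $C_0$ depends only on $D$. We work on this event.

(1) Stop the deletions at any time, and let $S$ be a cluster of the vertices deleted so far, of size $l\le\log^7n$. At least half of its vertices are not partners, and each of these had fewer than $d/4$ neighbours left when it was deleted. If such a vertex has degree above $d/2$, then it has at least $d/4$ neighbours in $S$. By \eqref{eq:sparse} this happens for at most $l/4$ vertices. So at least $l/4$ vertices of $S$ have degree at most $d/2$.

If $S$ is within distance one of $x$, then $S\cup\{x\}$ lies in a subtree with at most $2l+1$ vertices. The expected number of subtrees with $m$ vertices through $x$ is at most $(Cd)^m$. Given a subtree, the numbers of edges from its vertices to its complement are independent binomials. Hence such an $S$ exists with probability at most $(Cd)^{2l+1}e^{-c'dl}\le e^{-2cdl}$. One deletion step multiplies the largest cluster size by at most $5\log^4n$. A cluster larger than $\log^2n$ therefore forces one of size in $[\log^2n,\log^7n]$ at some time, which is negligible. Summing over $l$ proves (1).

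(2) The bound on clusters follows from (1). If $V(x)$ spans a cycle, then it spans one of length at most $2s(x)+7$. The expected number of cycles this short is at most $(Cd)^{C\log n/d+7}\le n^{\gamma/2}$. So w.o.p.\ a maximal disjoint family of them has at most $n^\gamma$ members. The set $V(x)$ meets this family for every $x\in\mathcal E$, and each vertex lies in at most $(\log n)^C$ sets $V(x)$. Thus $|\mathcal E|\le n^{2\gamma}$.

Now take a submatrix with columns in $S$. Among its rows with a single nonzero entry, keep one for each column. This preserves the kernel and does not increase $\sigma_+$. By \eqref{eq:sparse}, at most $4|S|+3C_0$ ones remain. The nonzero eigenvalues of the Gram matrix have this number as an upper bound for their sum, and their product is a positive integer. Since $\lambda\le e^\lambda$, the smallest is at least $e^{-4|S|-3C_0}$.

(3) Whether a vertex may be deleted depends only on earlier deletions among its neighbours. So the steps inside the cluster or piece can be repeated in $\Gamma_2$, and the order of deletions is irrelevant.

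(4) Given a subtree as in (1), the $40$th moment of the size of its $2$-neighbourhood is at most $(Cld^2)^{40}$. By the Cauchy--Schwarz inequality and the count in (1), vertices with $s(x)\ge1$ contribute at most $ne^{-cd}$ to the expectation. The other vertices contribute at most $nd^Ce^{-cd^{1/3}}$. By (2), we may cap each summand at $n^\gamma$. By (2) and (3), resampling a column then changes the sum by $O_\prec(1)$ w.o.p. Burkholder's inequality for the column exposure martingale bounds each fixed $L^q$ norm of the centred sum by $O_\prec(\sqrt n)$. Markov's inequality completes the proof.
\end{proof}

In particular, both dimensions of $K$ are $n(1+O(1/d))$ w.o.p.

\subsection{Resampling a column}
The \emph{block} $\tau$ of a core column $j$ is its connected component in the subgraph of the core induced by all columns and by the rows of core degree two. We call $j$ \emph{simple} if the core edges at the columns of $\tau$ form a tree. Then $\tau$ has $r$ rows and a set $\tau_c$ of $r+1$ columns, and $b\ge2$ edges leave it. They end at distinct rows $k_1,\dots,k_b$.

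Let $K'$ be $K$ with $\tau$ removed. Quantities built from $K'$ carry a prime. Let $\mathcal F_j$ record the vertex set of the core, the matrix $K'$, and the tree $\tau$ with the number of edges leaving each of its columns.

\begin{lemma}\label{lem:resample}
Given the vertex set of the core and all edges not inside it, $\sqrt dK$ is a Bernoulli matrix conditioned to have at least two ones in each row and column. If $j$ is simple, then $K'$ is the normalized core of $A$ without column $j$, and $\nu'=\nu+1$. Given $\mathcal F_j$, the rows $k_1,\dots,k_b$ are uniformly distributed among distinct rows of $K'$.
\end{lemma}

\begin{proof}
A leaf removal sequence remains valid if the core is replaced by any graph of minimum degree two on the same vertices. This proves the first claim. The sequence also remains valid when $j$ is deleted. It can then be continued by removing the rows of $\tau$ as leaves, which leaves $K'$, of minimum degree at least two. Finally, moving $k_1,\dots,k_b$ to other distinct rows of $K'$ preserves the block, the minimum degree condition and the number of edges.
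\end{proof}

Core columns outside $\mathcal E$ are simple. Simple columns satisfy $r\le s(j)$ and $b\le|V(j)|\le\log^6n$ w.o.p. We may therefore treat the $k_i$ as independent, at the price of a factor $1+O_\prec(1/n)$ in upper bounds and an error $O_\prec(1/n)$ in total variation. A simple column is \emph{standard} if $r=0$ and $|b-d|\le d^{2/3}$. Typical columns are standard, so w.o.p.
\begin{equation}\label{eq:shapes}
\frac1n\sum_{j\text{ simple, not standard}}\big(d(r+1)b\big)^{20}\le\frac1d .
\end{equation}

Let $B$ be the submatrix of $K$ with the rows of $K'$ and the columns $\tau_c$. Let $L$ be the Gram matrix of the submatrix on $\tau$, so that $v^TLv=d^{-1}\sum(v_a+v_{a'})^2$, with one term for each row of $\tau$. The kernel of $L$ is spanned by a sign vector $\varsigma$ with $\varsigma_j=1$, and $L\ge d^{-1}(r+1)^{-2}$ on $\varsigma^\perp$. Put
\[
\x=B\varsigma=d^{-1/2}\sum_i\pm e_{k_i}.
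\]
The Schur complement formula gives
\begin{equation}\label{eq:schur}
\big((K^TK-w)^{-1}\big)_{\tau_c\tau_c}=\big(L-w+B^T\mathcal P(w)B\big)^{-1},\qquad \mathcal P(w)=-w(K'K'^T-w)^{-1}.
\end{equation}
In particular, $Q_{\tau_c\tau_c}=(L/\eta+\eta+B^TQ'B)^{-1}$, so that
\begin{equation}\label{eq:var}
\frac1{g_j}=\min_{v_j=1}v^T\big(L/\eta+\eta+B^TQ'B\big)v\le\eta(r+1)+\x^TQ'\x .
\end{equation}
For vertices $x,y$ of $K'$ we also have
\begin{equation}\label{eq:minor}
G_{xy}-G'_{xy}=G_{x\tau}(G_{\tau\tau})^{-1}G_{\tau y},\qquad\sum_x|G_{xx}-G'_{xx}|\le\frac{2|\tau|}\eta .
\end{equation}
The inequality holds because the difference has rank at most $|\tau|$ and norm at most $2/\eta$.

\subsection{The index}

\begin{lemma}\label{lem:index}
We have $\Prob(|\nu|\le n^{2/3})\to1$. Under the assumptions of Theorem \ref{thm:gauss}, $\E\nu=(1+o(1))(M-N)$ and $(\nu-\E\nu)/\sqrt{2ne^{-d}}\to\mathcal Z$ in distribution. If $M=N=n$ and $d\ge d_0$ is fixed, then $|\nu|/\sqrt n$ and $\sqrt n/|\nu|$ are tight.
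\end{lemma}

\begin{proof}
Resample or erase one row or column. Let $Y$ be the total size of the pieces, in either graph, that contain a touched vertex. By Lemma \ref{lem:structure}(3), every piece that is not common to the two graphs lies in one of these. So the core and $\nu$ change by at most $Y$. Lemma \ref{lem:structure}(1) gives $\E Y^8\le d^C$, and the Efron--Stein inequality gives $\Var\nu\le nd^C$.

A new row with at least two entries, all in core columns, increases $\nu$ by exactly one. A random row has this property with probability at least $1-e^{-cd}$. Since $\E\nu=0$ for square matrices, $\E\nu=(1+o_d(1))(M-N)$. This proves the first claim, the formula for the mean, and the tightness of $|\nu|/\sqrt n$.

Let $Z_r,Z_c$ count the zero rows and columns. Write $\nu=M-N-Z_r+Z_c-R$. Here $R$ is the sum, over the pieces that are not isolated vertices of $\Gamma$, of the number of rows minus the number of columns. A piece that contributes to $R$ contains a vertex that became isolated during leaf removal, and a leaf that removed one of its neighbours. All neighbours of these two vertices lie in the piece.

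Fix a large absolute constant $l_0$ and resample a column $j$. If $R$ changes, then either a piece with a touched vertex has at least $l_0$ vertices, or, in one of the graphs, two vertices of degree below $l_0$ lie within distance $l_0+1$ of $j$, measured in the union of the graphs. This has probability at most $d^Ce^{-2d}$, and the change is at most $2Y$. The H\"older and Efron--Stein inequalities give $\Var R\le nd^Ce^{-3d/2}=o(ne^{-d})$.

The variables $Z_r,Z_c$ are binomial with variances $(1+o(1))ne^{-d}$, and their covariance is $O(nde^{-2d})$. Both are decreasing functions of $A$. By Newman's inequality \cite{Ne}, their joint characteristic function at $(a,a')$ differs from the product of the marginal ones by at most $C|aa'|\operatorname{Cov}(Z_r,Z_c)$. The central limit theorem follows.

Finally, fix $d$ and a small $\alpha>0$. Let $m=\lfloor\alpha n\rfloor$, and let $A_0$ be $A$ without its first $m$ rows. Call one of these rows \emph{plain} if it vanishes, or if it has at least two entries, all in core columns of $A_0$. Condition on $A_0$, on the set of plain rows, and on all other rows. The plain rows are then independent. Let $U$ count the nonzero ones. Outside an event of probability $C_d\alpha+o(1)$, the core of $A_0$ has at least $n/2$ columns and $U$ is binomial with variance at least $m/C_d$.

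Erasing a plain row leaves $\nu-U$ unchanged, unless that row meets a core column of $A_0$ that is not a core column of $A$ without that row. The expected number of such columns is at most $C_dm$, so this has probability at most $C_d\alpha$. By the Efron--Stein and Cauchy--Schwarz inequalities, the expected conditional variance of $\nu-U$ is at most $C_d\alpha^{1/2}m$. Chebyshev's inequality and the anticoncentration of $U$ give $\Prob(|\nu|\le\alpha^{1/8}\sqrt m)\le C_d\alpha^{1/8}+o(1)$.
\end{proof}

\section{Proof of local laws}\label{sec:local}

\subsection{A local law with constant accuracy}
Let $P_0$ be the orthogonal projection onto the span of those vectors in $\ker H$ that are supported in a single cluster. The support of such a vector, together with its neighbours, spans a cycle. Hence the range of $P_0$ is supported in $\mathcal E$.

Put $T=n^{5\gamma}$, and for $a\ge0$ write $\hat a=\min(a,T)$ and $a^\flat=\hat a+T^{-2}$. Let $\mathcal G_\Lambda(\eta)$ be the event that
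\[
\av g,\ \av h,\ \av{(g^\flat)^{\pm8}},\ \av{(h^\flat)^{\pm8}}\ \le\ \Lambda .
\]
Let $C_*=10^7$.

\begin{proposition}\label{prop:local}
Let $\eta_0\le\eta\le1$. W.o.p., $|\nu|\le4\kappa$ implies $\mathcal G_{C_*}(\eta)$, the estimate $|\av g(\eta+\av h)-1|\le\varepsilon'$, and
\begin{equation}\label{eq:uniform}
Q_{xx}-(P_0)_{xx}/\eta\le n^{4\gamma}\qquad\text{for all core vertices }x.
\end{equation}
\end{proposition}

We need three lemmas. The first is a small ball estimate.

\begin{lemma}\label{lem:smallball}
Let $Z_1,\dots,Z_q$ be i.i.d.\ random vectors and let $\alpha\in(0,1)$. Suppose that $\Prob(\|Z_1\|^2\notin[\alpha,1/\alpha])\le C\alpha$ and that $\E\av{Z_1,u}^2\le\alpha^5\|u\|^2$ for all $u$. Then $\Prob(\|w+\sum_iZ_i\|^2\le\alpha/4)\le C_q\alpha^q$ for all $w$.
\end{lemma}

\begin{proof}
Fix the set $J$ of indices with $\|Z_i\|^2\in[\alpha,1/\alpha]$. The other indices contribute a factor $(C\alpha)^{q-|J|}$. Condition on their vectors, and let $Z_0$ be the sum of these vectors and $w$. On our event, $\|Z_0\|\le(q+1)\alpha^{-1/2}$.

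Take the scalar product of the whole sum with $Z_i$, for $i\in J$. This shows that $|\av{Z_i,Z_l}|\ge\alpha/(2q)$ for some $l\in J\cup\{0\}$ with $l\ne i$. These pairs form a graph in which no element of $J$ is isolated. Choose a spanning forest, rooted at $0$ in the component of $0$. At least $|J|/2$ vertices are not roots. Integrating from the leaves, each of them contributes a factor $C_q\alpha^2$ by Chebyshev's inequality. Now sum over the forests and over $J$.
\end{proof}

\begin{lemma}\label{lem:uniform}
For fixed $\Lambda$ and $\eta_0\le\eta\le1$, w.o.p.\ $\mathcal G_\Lambda(\eta)$ implies \eqref{eq:uniform}.
\end{lemma}

\begin{proof}
Let $j$ be a core column, let $X$ be that column of $K$, and let $K^{(j)}$ be the rest. Then
\[
1/g_j=\eta+X^TQ^{(j)}X,\qquad Q^{(j)}=\eta(K^{(j)}K^{(j)T}+\eta^2)^{-1}.
\]
This matrix dominates the row block of $Q$, and its trace is larger by at most $1/\eta$. So on $\mathcal G_\Lambda$ all but $Cn^{1-\gamma}$ of its diagonal entries lie in $[n^{-\gamma},n^\gamma]$.

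Call a row \emph{free} if it has at least two entries in $K^{(j)}$. W.o.p.\ there are at least $n/2$ free rows. By Lemma \ref{lem:resample}, given $K^{(j)}$ and their number, the entries of $X$ in free rows occupy a uniformly random set. If $j$ is regular, there are at least $d/4$ of them. Condition on all but $q$ of these entries. Apply Lemma \ref{lem:smallball} with $\alpha=n^{-\gamma}$ to the vectors $(Q^{(j)})^{1/2}e_k$ at the remaining positions. Their second moment matrix is at most $2/(n\eta)\le\alpha^5$. Taking $q$ large, we get w.o.p.\ $g_j\le4dn^\gamma\le n^{2\gamma}$ for all regular columns.

Next let $j$ lie in a cluster $S$, and let $v$ be a vector on the core columns with $P_0v=0$. The rows adjacent to the columns in $S$ meet no other irregular column. By Lemma \ref{lem:structure}(2),
\[
v_j^2\le n^{\gamma}\Big(\|Kv\|^2+\max_{j'\text{ regular}}v_{j'}^2\Big).
\]
The left side of \eqref{eq:uniform} at $x=j$ is the supremum of $\eta v_j^2/(\|Kv\|^2+\eta^2\|v\|^2)$ over such $v$. The bound for regular columns therefore gives the claim. Rows are treated in the same way.
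\end{proof}

For a simple column we put
\[
m=\frac1d\sum_i(h'_{k_i})^\flat,\qquad\omega=\max_{i\ne l}|Q'_{k_ik_l}| .
\]

\begin{lemma}\label{lem:selfcons}
For fixed $\Lambda$, $a\in\{1,8,-8\}$ and $\eta_0\le\eta\le1$, w.o.p.\ $\mathcal G_\Lambda(\eta)$ implies
\[
\av{(g^\flat)^a}=(\eta+\av{h^\flat})^{-a}+o_d(1).
\]
\end{lemma}

\begin{proof}
Let $j$ be simple, and suppose that $K'$ satisfies $\mathcal G_{2\Lambda}$. By Lemmas \ref{lem:resample} and \ref{lem:uniform}, w.o.p.\ at most $n^{2\gamma}$ of its rows have $h'_k>T$. We claim that
\begin{equation}\label{eq:condmean}
\big|\E[(g_j^\flat)^a\mid\mathcal F_j]-(\eta+\av{h'^\flat})^{-a}\big|\le\varepsilon_j,
\end{equation}
where $\varepsilon_j=o_d(1)$ if $j$ is standard, and $\varepsilon_j=C(d(r+1)b)^8$ otherwise.

By the Ward identity, outside an event of conditional probability $O_\prec((n\eta)^{-1/2})$ we have $\omega\le(n\eta)^{-1/4}$ and $h'_{k_i}\le T$ for all $i$. Since $(g_j^\flat)^a\prec1$, we may assume this. Then \eqref{eq:var} gives $1/g_j^\flat\le r+2+m$.

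If $j$ is standard, then $1/g_j=\eta+m+O(T^{-2})$ and $g_j^\flat\le1+C/m$. Rosenthal's inequality shows that $m-\av{h'^\flat}$ is $o_d(1)$ in $L^8$. The inequality between arithmetic and geometric means gives $\E[m^{-16}\mid\mathcal F_j]\le C$. These facts prove \eqref{eq:condmean} in the standard case.

In general, a competitor $v$ in \eqref{eq:var} satisfies $\big||v_{j'}|-1\big|^2\le rd\,v^TLv$ for all $j'\in\tau_c$. So either $v^TLv\ge1/(4(r+1)d)$, or all $|v_{j'}|$ lie in $[1/2,3/2]$. The off-diagonal entries of $Q'$ contribute at most $n^{-\delta/5}\|v\|_\infty^2$. Hence
\[
\frac1{g_j}\ge\min\Big\{\frac1{8(r+1)d},\ \frac{h'_{k_1}}{4d}-3n^{-\delta/5}\Big\},\qquad g_j^\flat\le Cd\Big(r+1+\frac1{(h'_{k_1})^\flat}\Big),
\]
and \eqref{eq:condmean} follows.

Now fix $\varepsilon_1>0$. Let $\chi\in[0,1]$ be a Lipschitz function of the six averages in $\mathcal G_\Lambda$, equal to one on $\mathcal G_\Lambda$ and to zero outside $\mathcal G_{2\Lambda}$. Put
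\[
Z=\pm\frac1n\sum_j\big[(g_j^\flat)^a-(\eta+\av{h^\flat})^{-a}\big],\qquad W=\chi\cdot(Z-\varepsilon_1)_+ .
\]
By \eqref{eq:minor}, computing $W$, $\chi$ or $\av{h^\flat}$ from $K'$ changes it by at most $\alpha$, where $\alpha=n^{C\gamma}/(n\eta)\le n^{-\delta/2}$.

In $\E W^{\ell+1}=\E[W^\ell\chi(Z-\varepsilon_1)]$, make this replacement in the term of each simple column $j$. Apply \eqref{eq:condmean}, and then undo the replacement. The columns that are not simple contribute $O_\prec(1/n)$ to $Z$. By \eqref{eq:shapes}, $n^{-1}\sum_j\varepsilon_j\le\varepsilon_1$. We obtain the recursive moment estimate
\[
\E W^{\ell+1}\prec\alpha\,\E(W+\alpha)^{\ell-1}+n^{-D}.
\]
Thus $\|W\|_{\ell+1}\prec\alpha^{1/2}$ for each fixed $\ell$. Markov's inequality shows that $W\le\varepsilon_1$ w.o.p.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
At $\eta=1$ we have $1\le1/g_j\le1+\deg(j)/d$, and likewise for rows. So $\mathcal G_{C_*}(1)$ holds w.o.p. Suppose that $\mathcal G_{C_*}$ holds at some point of $[\eta,2\eta]$. Then $\mathcal G_{2^8C_*}(\eta)$ holds, and Lemmas \ref{lem:uniform} and \ref{lem:selfcons} apply. By \eqref{eq:uniform} and $|\mathcal E|\le n^{2\gamma}$, we have $\av{g^\flat}=\av g+o(1)$, and likewise for $h$. Therefore
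\[
\av g=(\eta+\av h)^{-1}+o_d(1),\qquad\av h=(\eta+\av g)^{-1}+o_d(1).
\]
Since $|\av h-\av g|\le4$ by \eqref{eq:index}, both averages lie in $[1/7,6]$. The cases $a=\pm8$ of Lemma \ref{lem:selfcons} now give $\mathcal G_{C_*}(\eta)$. Induction over $O(\log n)$ scales completes the proof.
\end{proof}

\subsection{A refined local law at the scale of the gap}
Let $\rho^2$ be the value of $\av g\av h$ at $\eta_0$, and define
\begin{equation}\label{eq:p}
\fp(\zeta)=\frac12\Big(\frac\nu\kappa+\sqrt{\frac{\nu^2}{\kappa^2}-4\rho^2\zeta}\,\Big).
\end{equation}
By \eqref{eq:index}, $\fp(-1)=\av{h(\eta_0)}$. We write $\E_*$ for expectation restricted to the event $|\nu|\le3\kappa$.

\begin{proposition}\label{prop:refined}
Let $t\in[1,2]$ and $\Phi=n^{-2}\sum_{x,y}\min\{|G_{xy}(\ii t\eta_0)|,T^2\}^4$. Then, uniformly in $t$,
\[
\E_*\Phi\prec\kappa^{-3/2},\qquad
\E_*\Big\langle\Big|t\,\hat h(t\eta_0)-\hat h(\eta_0)\frac{\fp(-t^2)}{\fp(-1)}\Big|^4\Big\rangle\prec\kappa^{-3/2}.
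\]
\end{proposition}

We first make some preparations. Call a vertex $x$ \emph{singular} if $Q_{xx}(\eta_0)>T/2$, or if $|G_{xy}(\ii t\eta_0)|>T^2$ for some $y$ and some $t\in[1,2]$. Call $K$ \emph{admissible} if $\mathcal G_{C_*}(\eta_0)$ holds, $|\rho^2-1|\le2\varepsilon'$, the dimensions are $n(1+O(1/d))$, and at most $n^{2\gamma}$ vertices are singular. Note that
\[
|\lambda-\ii\eta|^{-1}\le1+C\sum_{l\ge0:\,2^l\eta_0\le1}\frac{2^l\eta_0}{\lambda^2+4^l\eta_0^2}\qquad(\eta\ge\eta_0).
\]
So by Proposition \ref{prop:local}, w.o.p.\ on $|\nu|\le4\kappa$, the matrix $K$ is admissible and its singular vertices lie in $\mathcal E$.

A core column is \emph{good} if $\tau\cap\mathcal E=\emptyset$, $K'$ is admissible, and no $k_i$ is singular for $K'$. By Lemma \ref{lem:resample}, the number of core columns that are not good has $\E_*$-expectation $O_\prec(1)$.

Suppose that $Y$ is a complex symmetric matrix with $\|Y\|\prec1$ and $|\varsigma^TY\varsigma|^{-1}\prec1$, and that $\eta\le2\eta_0$. The Schur complement with respect to $\varsigma$ and $\varsigma^\perp$ gives
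\begin{equation}\label{eq:invert}
(L/\eta+Y)^{-1}=\frac{\varsigma\varsigma^T}{\varsigma^TY\varsigma}+O_\prec(\eta).
\end{equation}
For a good column, \eqref{eq:var} and $g_j\le T$ give $\x^TQ'\x\ge1/(2T)$ at $\eta=t\eta_0$. So \eqref{eq:invert} applies, and for vertices $y$ of $K'$,
\begin{equation}\label{eq:cavity}
g_j=\frac1{\x^TQ'\x}+O_\prec(\eta),\qquad|G_{jy}|\le\frac{|\x^TG'e_y|}{\x^TQ'\x}+O_\prec(\eta).
\end{equation}
If in addition $\omega\le T^{-2}$, then $\x^TQ'\x\ge m/2$.

Finally, let $K'$ be admissible, and let $\psi$ be an $\mathcal F_j$-measurable function on its rows. Denote its mean and its norms under the uniform measure by $\bar\psi$ and $\|\psi\|_q$. For $a\in\{1,2\}$ and any fixed signs,
\begin{equation}\label{eq:transfer}
\E\Big[\Big|m^{-a}\sum_i\pm\psi_{k_i}\Big|^4\,\Big|\,\mathcal F_j\Big]^{1/4}\le C\Big(\frac db\Big)^a\Big(b^{1/4}\|\psi\|_4+b^{1/2}\|\psi\|_2+b|\bar\psi|\Big).
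\end{equation}
To see this, split the $b\ge2$ indices into two halves. For the sum over one half, bound $m$ from below using only the other half. Then use independence, Jensen's inequality for $m^{-4a}$, and Rosenthal's inequality for the sum.

\begin{proof}[Proof of Proposition \ref{prop:refined}]
All truncated quantities are $O_\prec(1)$. Hence columns that are not good, singular vertices $y$, and pairs within one block contribute $O_\prec(1/n)$ to our averages. Since $\kappa\le n^{2/3}$, the quantities $1/n$, $\eta_0^4$ and $\kappa^{-2}$ are all at most $\kappa^{-3/2}$.

\emph{First estimate.} Let $j$ be good. By the Ward identity, $\omega>T^{-2}$ has conditional probability $O_\prec(1/\kappa)$, and $n^{-1}\sum_y|G_{jy}|^4\prec1/\kappa$. So this event contributes $O_\prec(\kappa^{-2})$.

Otherwise, use \eqref{eq:cavity} and \eqref{eq:transfer} with $a=1$ and $\psi_k=G'_{ky}\mathbf 1(k\text{ not singular})$. For nonsingular $y$, the Ward identity gives $|\bar\psi|^2\le\|\psi\|_2^2\prec1/\kappa$. Thus the conditional expectation of $n^{-1}\sum_y|G_{jy}|^4$, restricted to good $j$, is at most
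\[
w_j\Phi'+O_\prec(\kappa^{-3/2}),\qquad w_j=Cd^2b^{-3}.
\]
By \eqref{eq:shapes}, $n^{-1}\sum_jw_j\le C/d$. For good $j$ we have $\|(G_{\tau\tau})^{-1}\|\prec1$, again by the Schur complement formula. So \eqref{eq:minor} and the Ward identity give $\Phi'\le C\Phi+O_\prec(\kappa^{-2})$. Adding the same estimate for rows, we get $\E_*\Phi\le(C/d)\E_*\Phi+O_\prec(\kappa^{-3/2})$. This proves the first claim.

\emph{Second estimate.} Mark quantities at $t\eta_0$ with a star, and leave those at $\eta_0$ unmarked. Put
\[
\theta_r=\frac{\av{\hat h^*}}{\av{\hat h}},\quad\theta_c=\frac{\av{\hat g^*}}{\av{\hat g}},\quad
\Delta_r=\av{|\hat h^*-\theta_r\hat h|^4},\quad\Delta_c=\av{|\hat g^*-\theta_c\hat g|^4}.
\]
Both ratios lie in $[1/2,2]$. For good $j$, \eqref{eq:cavity} yields
\[
\Big|g_j^*-\frac{g_j}{\theta_r'}\Big|\le\frac C{m^2}\Big|\frac1d\sum_i\psi_{k_i}\Big|+O_\prec(\omega+\omega^*+\eta_0),\qquad\psi=\hat h'^*-\theta_r'\hat h' .
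\]
This is trivial if $\omega$ or $\omega^*$ exceeds $T^{-2}$. Here $\bar\psi=0$ by the choice of $\theta_r'$. So by \eqref{eq:transfer}, the first term has conditional fourth moment at most $Cd^4b^{-6}\Delta_r'$. The fourth moments of $\omega$ and $\omega^*$ are controlled by the first estimate, applied to $K'$.

By \eqref{eq:minor}, $|\theta_r'-\theta_r|\prec1/\kappa$ and
\[
\Delta_r'\le C\Delta_r+O_\prec\Big(\kappa^{-3/2}+\frac1n\sum_x\sum_{y\in\tau}\big(|G_{xy}|^4+|G^*_{xy}|^4\big)\Big).
\]
Each $y$ lies in the blocks of $O_\prec(1)$ columns. So the last sum, averaged over $j$, is also controlled by the first estimate. With \eqref{eq:shapes} we arrive at
\[
\E_*\av{|\hat g^*-\hat g/\theta_r|^4}\le\frac Cd\,\E_*\Delta_r+O_\prec(\kappa^{-3/2}).
\]
For admissible $K$, the average on the left bounds both $\Delta_c$ and $|\theta_r\theta_c-1|^4$, up to a constant. Exchanging rows and columns and adding the two inequalities, we obtain
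\[
\E_*\big[\Delta_r+\Delta_c+|\theta_r\theta_c-1|^4\big]\prec\kappa^{-3/2}.
\]
Finally, $\av{g^*}\av{h^*}=\rho^2\theta_r\theta_c+O_\prec(1/\kappa)$, while $\av{h^*}-\av{g^*}=\nu/(t\kappa)$. Solving for $\av{h^*}$ gives
\[
t\theta_r=\fp(-t^2)/\fp(-1)+O_\prec(|\theta_r\theta_c-1|+1/\kappa),
\]
and the second claim follows.
\end{proof}

\section{Proof of the Gaussian limit for the smallest positive singular value}\label{sec:edge}

\subsection{From the core to the whole matrix}
Fix a leaf removal sequence, chosen as a function of the vertex set of the core and the edges not inside it. Order the rows as partners, core rows, and remaining rows. Order the columns as remaining columns, core columns, and partners. A vertex deleted as a leaf or as an isolated vertex has only partners as neighbours. Hence
\[
A=\begin{pmatrix}A_{11}&A_{12}&A_{13}\\0&\sqrt dK&A_{23}\\0&0&A_{33}\end{pmatrix}.
\]
The matrix $A_{11}$ is surjective and $A_{33}$ is injective, since each contains a triangular square submatrix of full size with unit diagonal. Both are block diagonal over the pieces, so $\|A_{11}^+\|,\|A_{33}^+\|\prec1$ w.o.p.

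Let $P_c$ and $P_r$ project onto the right and left singular vectors of $K$ with singular values in $(0,n^{-1/4}]$.

\begin{lemma}\label{lem:extension}
W.o.p., $|\nu|\le4n^{2/3}$ implies $\|A_{11}^+A_{12}P_c\|,\|P_rA_{23}A_{33}^+\|\le d^{-2}$ and
\[
\|K^+\|/\sqrt d\le\|A^+\|\le(1+d^{-2})^2\|K^+\|/\sqrt d+O_\prec(n^{1/4}).
\]
\end{lemma}

\begin{proof}
The Cauchy--Schwarz inequality on each piece gives $\|A_{11}^+A_{12}v\|^2\le\sum_jw_jv_j^2$. The weights $w_j$ depend only on the edges outside the core. By Lemma \ref{lem:structure}(2), they satisfy $w_j\le Ce^{4s(j)}s(j)|V(j)|$. Round each nonzero weight up to a power of two that is at least one. Then w.o.p.\ $\max_jw_j\prec1$ and $\sum_jw_j\le Cnd^{-21}$.

By Lemma \ref{lem:resample}, the columns of $K$ are in uniformly random order relative to these weights. By \eqref{eq:uniform} at $\eta=n^{-1/4}$, we have $\beta:=\max_j(P_c)_{jj}\prec n^{-1/4}$. We use the matrix Chernoff bound for sampling without replacement \cite[Theorem 2.2]{Tr}. It implies that a sum of $l$ samples from a family of positive semidefinite matrices, of dimension at most $2n$ and norm at most $\beta$, has norm above $y$ with probability at most $2n2^{-y/\beta}$. This holds whenever $y$ is at least $6l$ times the norm of the mean of the family. Apply this to the matrices $P_ce_je_j^TP_c$, on each level set of $w$. We get
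\[
\Big\|\sum_jw_jP_ce_je_j^TP_c\Big\|\le Cd^{-21}+O_\prec(n^{-1/4})\le d^{-4}.
\]
The bound for rows is the same.

Next, $A=L_0\operatorname{diag}(A_{11},\sqrt dK,A_{33})R_0$, where
\[
L_0=\begin{pmatrix}1&0&0\\0&1&A_{23}A_{33}^+\\0&0&1\end{pmatrix},\qquad
R_0=\begin{pmatrix}1&A_{11}^+A_{12}&A_{11}^+A_{13}\\0&1&0\\0&0&1\end{pmatrix}.
\]
So $A^-=R_0^{-1}\operatorname{diag}(A_{11}^+,K^+/\sqrt d,A_{33}^+)L_0^{-1}$ satisfies $AA^-A=A$, which implies $\|A^+\|\le\|A^-\|$. Since $\|K^+-P_cK^+P_r\|\le n^{1/4}$, the upper bound follows.

For the lower bound, let $y$ be in the range of $K$. The equation $Av=(0,y,0)$ is solvable, and each solution has $v_3=0$ and $\sqrt dKv_2=y$. Hence $\|v\|\ge\|K^+y\|/\sqrt d$.
\end{proof}

The entries of $A$ are not centred, so we also need the following estimate.

\begin{lemma}\label{lem:flat}
Outside an event of probability $n^{-1/2}$, $|\nu|\le4n^{2/3}$ implies that $d\av{\mathbf 1,u}^2/n\le\varepsilon/4$ for all unit vectors $u$ in the range of $P_r$.
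\end{lemma}

\begin{proof}
Let $X=(A-\E A)/\sqrt d$, and let $e_r,e_c$ be the constant unit vectors on all rows and all columns. Expand $e_c^T(X^TX)^le_c$ as a sum over walks. Only walks that use each edge at least twice contribute to the mean. Those that traverse a tree, each edge exactly twice, give the $l$th moment of the Marchenko--Pastur law $\mu_{\rm MP}$ on $[0,4]$. The others give $O_l(d^{-1/2})+o(1)$. The same count for pairs of walks bounds the variance by $d^{C_l}/n$.

For a fixed integer $q$, put $w=(1-X^TX/4)^qe_c$. The density of $\mu_{\rm MP}$ is of order $x^{-1/2}$ near zero. So with probability at least $1-n^{-2/3}$,
\[
\av{e_c,w}\ge cq^{-1/2},\qquad\|Xw\|\le Cq^{-3/4},\qquad\|w\|\le C,
\]
with absolute constants. The vector $\tilde u=(0,u,-(A_{23}A_{33}^+)^Tu)$ satisfies $\|A^T\tilde u\|\le\sqrt d\,n^{-1/4}$, and it is within $d^{-2}$ of $(0,u,0)$. Take its scalar product with
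\[
Aw/\sqrt d=(1+o(1))\sqrt d\,\av{e_c,w}e_r+Xw .
\]
This gives $\sqrt d\,|\av{e_r,\tilde u}|\le Cq^{-1/4}+o(1)$. It remains to choose $q$ large.
\end{proof}

\subsection{Absence of outliers}
Put $\zeta_i=(1-(4-i)\varepsilon)/4$ for $i=1,2,3$. For a positive measure $\mu$ on $[0,\infty)$ define
\[
F_\mu(\zeta)=\int\frac{-\zeta}{\xi-\zeta}\,\mu(d\xi).
\]

\begin{lemma}\label{lem:continuation}
Let $\fp$ be as in \eqref{eq:p}, with $1\le\nu/\kappa\le3$ and $|\rho^2-1|\le\varepsilon/4$. Suppose that $a\ge0$, $F_\mu(-1)+a\le Y$, and $\|F_\mu-a\fp\|_{L^4[-4,-1]}\le\alpha Y$ with $\alpha\le1/2$. Then
\[
\int_{[0,\zeta_3]}\xi\,\mu(d\xi)+\sup_{|\zeta|\le\zeta_2}\Big|F_\mu(\zeta)+\int_{[0,\zeta_3]}\frac{\xi\,\mu(d\xi)}{\xi-\zeta}-a\fp(\zeta)\Big|\le CY\alpha^{c},
\]
where $C$ and $c>0$ depend only on $\varepsilon$.
\end{lemma}

\begin{proof}
The function $F_\mu-a\fp$ is analytic and $O(Y)$ on compact subsets of $\mathbb C\setminus[0,\infty)$. Its derivative is therefore $O(Y)$ on $[-4,-1]$, and the $L^4$ bound gives a uniform bound $CY\alpha^{1/2}$ there. By the two-constants theorem, it is at most $CY\alpha^{c'}$ for $|\zeta+1|\le1/2$.

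The function $\fp$ is analytic and bounded for $|\zeta+1|<1+\zeta_*$, where $\zeta_*=(1-\varepsilon/4)/4>\zeta_3$. Comparing Taylor coefficients at $-1$, we get for $l\ge1$
\[
\int\frac{\xi\,\mu(d\xi)}{(1+\xi)^{l+1}}\le CY\big((1+\zeta_*)^{-l}+2^l\alpha^{c'}\big).
\]
Multiply by $(1+\zeta_3)^{l+1}$ and take $l$ to be a small multiple of $\log(1/\alpha)$. This bounds the first term of the lemma.

The function inside the supremum extends analytically to $\mathbb C\setminus[\zeta_3,\infty)$, is $O(Y)$ on compact subsets, and is now known to be small for $|\zeta+1|\le1/2$. Apply the two-constants theorem again.
\end{proof}

\begin{proposition}\label{prop:outliers}
Outside an event of probability $O(n^{-c})$, $\kappa\le\nu\le2\kappa$ implies $\sigma_+(K)^2>\zeta_1\eta_0^2$.
\end{proposition}

\begin{proof}
In this proof all expectations are restricted to $\kappa\le\nu\le2\kappa$. Let $\mathcal N(\zeta)$ count the eigenvalues of $K^TK/\eta_0^2$ in $[0,\zeta]$, on the orthogonal complement of the range of $P_0$. We show that for fixed $\zeta_1\le\zeta'<\zeta''\le\zeta_2$ and large $n$,
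\begin{equation}\label{eq:iterate}
\E\mathcal N(\zeta')\le\kappa^{-c}\big(\E\mathcal N(\zeta'')+1\big),
\end{equation}
where $c>0$ does not depend on $\zeta',\zeta''$. By Proposition \ref{prop:local}, $\E\mathcal N(\zeta_2)\le C\kappa$. Finitely many applications of \eqref{eq:iterate} then prove the proposition.

Choose a smooth $f$, compactly supported in $(-\zeta'',\zeta'')$, that equals one on $[0,\zeta']$ and is nonincreasing on $[0,\infty)$. Let $\mu_j$ be the spectral measure of $K^TK/\eta_0^2$ at $e_j$, and put
\[
\mathcal N_f=\sum_j\Big(\int f\,d\mu_j-(P_0)_{jj}\Big)\ge\mathcal N(\zeta').
\]

\emph{Step 1: discarding columns.} Call a good column \emph{isotropic} if the functions
\[
t\,h'_{k_i}(t\eta_0)-h'_{k_i}(\eta_0)\frac{\fp'(-t^2)}{\fp'(-1)}\qquad\text{and}\qquad Q'_{k_ik_l}(t\eta_0)\quad(i\ne l)
\]
all have norm at most $\kappa^{-1/16}$ in $L^4([1,2],dt)$. Here $\fp'$ is the function \eqref{eq:p} built from $K'$. By Lemma \ref{lem:resample} and Proposition \ref{prop:refined} for $K'$, the expected number of core columns that are not isotropic is $O_\prec(n\kappa^{-5/4})$. By \eqref{eq:uniform}, each of them contributes $O_\prec(\eta_0)$ to $\mathcal N_f$. Their total expected contribution is thus $O_\prec(\kappa^{-1/4})$.

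\emph{Step 2: expansion inside the gap.} Let $j$ be isotropic. Let $\xi_\alpha$ be the eigenvalues of $K'K'^T/\eta_0^2$ in $(0,\zeta'']$, with unit eigenvectors $u_\alpha$. Put
\[
\beta_\alpha=(\xi_\alpha/\eta_0)^{1/2}B^Tu_\alpha,\qquad\mathfrak b=\sum_\alpha\|\beta_\alpha\|^2,\qquad\Pi(\zeta)=\sum_\alpha\frac{\beta_\alpha\beta_\alpha^T}{\xi_\alpha-\zeta}.
\]
By \eqref{eq:schur},
\[
\frac1{\eta_0}\int\frac{\mu_j(d\xi)}{\xi-\zeta}=\big((\mathcal A(\zeta)-\Pi(\zeta))^{-1}\big)_{jj},\qquad
\mathcal A(\zeta)=\frac L{\eta_0}-\eta_0\zeta+\frac{B^T\mathcal P(\eta_0^2\zeta)B}{\eta_0}+\Pi(\zeta).
\]
The matrix $\mathcal A$ is analytic for $|\zeta|<\zeta''$. Fix a smaller closed disc $\mathcal D$ whose interior contains the support of $f$. On $\mathcal D$ we have $\|\mathcal A-L/\eta_0\|\prec1$.

For a vector $v$ on the rows of $K'$, the function $v^T\mathcal P(\eta_0^2\zeta)v/\eta_0$ is of the form $F_\mu(\zeta)$. At $\zeta=-t^2$ it equals $t\,v^TQ'(t\eta_0)v$. Apply Lemma \ref{lem:continuation} to $v=e_{k_i}$ and to $v=\x$. For some $c_1\in(0,1/4)$ depending only on $\varepsilon$, we obtain on $\mathcal D$
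\[
\mathfrak b\prec\kappa^{-c_1},\qquad\varsigma^T\mathcal A(\zeta)\varsigma=a_\x\fp'(\zeta)+O_\prec(\kappa^{-c_1}),\qquad a_\x=\frac1{d\av{h'}}\sum_ih'_{k_i}.
\]
Here $h'$ is taken at $\eta_0$. The poles in $(\zeta'',\zeta_3]$ are covered by the first bound of that lemma.

Since $\x^TQ'\x\ge1/(2T)$ at every $t\eta_0$, isotropy gives $a_\x\ge c/T$, and hence $a_\x=(1+o(1))m/\av{h'}$. Moreover, $|\fp'|\ge1/2$ because $\nu'\ge\kappa$. So \eqref{eq:invert} gives
\[
\mathcal A(\zeta)^{-1}=\frac{\varsigma\varsigma^T}{a_\x\fp'(\zeta)}+O_\prec(\kappa^{-c_1}).
\]

Take an almost analytic extension $\tilde f$ of $f$, supported in $\mathcal D$, with $|\bar\partial\tilde f|\le C_l|\operatorname{Im}\zeta|^l$ for a large $l$. The Helffer--Sj\"ostrand formula reads
\[
\int f\,d\mu_j=\frac1\pi\int\bar\partial\tilde f(\zeta)\int\frac{\mu_j(d\xi)}{\xi-\zeta}\,d^2\zeta .
\]
The strip $|\operatorname{Im}\zeta|\le\kappa^{-c_1/2}$ contributes $O(n^{-10})$, both here and to each term of the following expansion. Outside the strip,
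\[
(\mathcal A-\Pi)^{-1}=\mathcal A^{-1}+\mathcal A^{-1}\Pi\mathcal A^{-1}+O_\prec\big(\mathfrak b^2|\operatorname{Im}\zeta|^{-2}\big).
\]
The first term is analytic and integrates to zero. The second contributes $\sum_\alpha f(\xi_\alpha)(\mathcal A(\xi_\alpha)^{-1}\beta_\alpha)_j^2$. Since $\xi_\alpha/\fp'(\xi_\alpha)^2\le4\zeta_2=1-2\varepsilon$, we conclude that
\begin{equation}\label{eq:mass}
\int f\,d\mu_j\le(1-2\varepsilon)\sum_\alpha f(\xi_\alpha)\frac{\av{\x,u_\alpha}^2}{a_\x^2}+O_\prec\Big(\kappa^{-c_1}\sum_\alpha\|B^Tu_\alpha\|^2+n^{-10}\Big).
\end{equation}

\emph{Step 3: averaging.} Let $K'$ be admissible, and let $u$ be an $\mathcal F_j$-measurable unit vector. Then $\E[\|B^Tu\|^2\mid\mathcal F_j]\prec1/n$. We claim that also
\begin{equation}\label{eq:drift}
\E\Big[\frac{\av{h'}^2\av{\x,u}^2}{m^2}\,\Big|\,\mathcal F_j\Big]\le\frac{w_j}n\Big(1+\frac dn\av{\mathbf 1,u}^2\Big),
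\end{equation}
where $w_j=1+\varepsilon/4$ for standard $j$, and $w_j=C(db)^2$ otherwise.

For the second case, use $\av{\x,u}^2\le(b/d)\sum_iu_{k_i}^2$, and in the $i$th term bound $m$ from below by a summand with another index. In the standard case,
\[
\E[\av{\x,u}^2\mid\mathcal F_j]\le(1+o_d(1))\,n^{-1}\big(1+d\av{\mathbf 1,u}^2/n\big).
\]
This handles the event $m\ge(1-\varepsilon/20)\av{h'}$. On its complement, use the same bound on $\av{\x,u}^2$ as before, and omit the $i$th summand of $m$ in the $i$th term. The remaining summands are nonnegative with bounded second moments, so their sum falls below this level with probability at most $e^{-cd}$. Since that sum has a bounded fourth negative moment, the complement contributes at most $Cde^{-cd}/n$. This proves \eqref{eq:drift}.

By Lemma \ref{lem:flat} for $K'$, the bracket in \eqref{eq:drift} is at most $1+\varepsilon/4$ for every $u_\alpha$, outside an event of probability $n^{-1/2}$. That event costs only $O_\prec(n^{-1/2})$ in $\E\mathcal N_f$, because $\sum_\alpha\av{\mathbf 1,u_\alpha}^2\le2n$.

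Finally, $K'^TK'$ is a principal submatrix of $K^TK$. For good $j$, its kernel contains the column part of the range of $P_0$. Cauchy interlacing therefore gives
\[
\sum_\alpha f(\xi_\alpha)\le\mathcal N_f,\qquad\#\{\alpha\}\le\mathcal N(\zeta'').
\]
For columns that are not good, both left sides are $O(\kappa)$ when $K'$ is admissible. Their total cost is $O_\prec(\kappa/n)$. Sum \eqref{eq:mass} over $j$, and use $n^{-1}\sum_jw_j\le1+\varepsilon/2$, which follows from \eqref{eq:shapes}. We obtain
\[
\E\mathcal N_f\le(1-\varepsilon)\E\mathcal N_f+O_\prec\big(\kappa^{-c_1}(\E\mathcal N(\zeta'')+1)\big).
\]
For $\gamma$ small enough, this proves \eqref{eq:iterate} with $c=c_1/2$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:index} and transposition, it suffices to treat $n^\delta\le\nu\le n^{2/3}$. Cover this range by $O(\log n)$ intervals $[\kappa,(1+\varepsilon)\kappa]$. On each of them, Proposition \ref{prop:outliers} gives $\sigma_+(K)\ge(1-3\varepsilon)\kappa/(2n)$, outside an event of probability $O(n^{-c})$.

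For the upper bound, let $\mu$ be $1/\kappa$ times the eigenvalue counting measure of $KK^T/\eta_0^2$. Then $F_\mu(-t^2)=t\av{h(t\eta_0)}$. By Proposition \ref{prop:local} and \eqref{eq:index}, w.o.p.\ $F_\mu$ is within $C\varepsilon'$ of
\[
\tfrac12\big(a+\sqrt{a^2-4\zeta}\,\big),\qquad a=\nu/\kappa\in[1,1+\varepsilon],
\]
on a fine grid of $[-4,-1]$. By monotonicity, this extends to the whole interval.

Suppose that $\mu$ has no mass in $(0,\zeta_4)$, where $\zeta_4=(1+2\varepsilon)^2/4$. Then $F_\mu$ is analytic on $\mathbb C\setminus[\zeta_4,\infty)$, with locally uniform bounds that depend only on $\varepsilon$. Such functions form a normal family, whereas the comparison function has a branch point at $a^2/4<\zeta_4$. By Montel's theorem, this is impossible once $\varepsilon'$ is small enough in terms of $\varepsilon$. Hence $\sigma_+(K)\le(1+2\varepsilon)\kappa/(2n)$.

We have shown that $\sigma_+(K)=(1+O(\varepsilon))\nu/(2n)$ with probability tending to one. In particular $\|K^+\|\ge n^{1/3}$, so the additive error in Lemma \ref{lem:extension} is negligible. That lemma gives $\sigma_+(A)=(1+O(\varepsilon))\sqrt d\,\nu/(2n)$, and $\varepsilon$ was arbitrary.
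\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:gauss} and \ref{thm:fixed}]
In the setting of Theorem \ref{thm:gauss} we have $ne^{-d}\ge n^\delta$. By Lemma \ref{lem:index}, $|\nu|\ge n^{\delta/4}$ with probability tending to one. Theorem \ref{thm:main} then shows that $2n\sigma_+(A)/(\sqrt d\,|\nu|)\to1$ in probability. Both statements follow from the limit law of $\nu$ and from
\[
\sqrt p\,|\sqrt M-\sqrt N|=(1+o(1))\sqrt d\,|M-N|/(2n).
\]
The first statement of Theorem \ref{thm:fixed} follows from Theorem \ref{thm:main} and the tightness in Lemma \ref{lem:index}. If the second failed, a diagonal sequence with $d\to\infty$ sufficiently slowly would contradict Theorem \ref{thm:gauss}.
\end{proof}

\end{document}
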